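\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{mtheorem}{Theorem}
\newtheorem{lema}{Lemma}[section]
\newtheorem{theorem}[lema]{Theorem}
\newtheorem{cor}[lema]{Corollary}
\newtheorem{prop}[lema]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lema]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[lema]{Remark}
\newtheorem{exa}[lema]{Examples}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf 1}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\toba}{\mathfrak B}
\newcommand{\Ga}{\Gamma}
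\newcommand{\La}{\Lambda}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pure}{\mathrm{pure}}
\newcommand{\Vect}{\mathrm{Vec}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\comod}{comod}

\begin{document}

\title{Frobenius kernels of connected quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a complex Hopf algebra without zero divisors that is a finite
module over a central Hopf subalgebra $\cO(G)$. We show that its Frobenius
kernel $A/\cO(G)^+A$ is Morita equivalent to the bosonization of a Nichols
algebra of diagonal type over a finite abelian group with a $3$-cocycle.
More precisely, we classify the finite tensor categories with a torus action
whose complexified equivariant Grothendieck ring is a domain.
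\end{abstract}

\maketitle

\section{Introduction and preliminaries}

\subsection{Introduction}
Which finite-dimensional Hopf algebras can be the Frobenius kernel of a
quantum group? The quantized coordinate algebra $A=\cO_\epsilon(G)$ at an odd
root of $1$ is the middle term of a central exact sequence
\begin{equation}\label{eq:seq}
1\to \cO(G)\to A\to H\to 1,
\end{equation}
where $H$ is dual to the small quantum group \cite{DL}. Andruskiewitsch and
Garc\'\i a based their study of quantum subgroups on this sequence \cite{AGa}.
They pointed out how few sources of finite-dimensional Hopf algebras are
known, and proposed that finite quotients of quantized coordinate algebras
should matter for the classification problem. The De Concini--Kac algebras
and their Borel subalgebras give further sequences of the form
\eqref{eq:seq}. In all these examples a root system is part of the input.

We prove that the root system is forced. Take any sequence \eqref{eq:seq} in
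which $G$ is an affine algebraic group, $\cO(G)$ is central and $A$ is a
finite $\cO(G)$-module. Assume only that $A$ is a domain, which is the quantum
form of connectedness. Then the tensor category of $H$-comodules is obtained,
by an explicit construction, from a finite-dimensional Nichols algebra of
diagonal type. Thus $H$ has one of the root systems classified by
Heckenberger \cite{H2}. If $\dim H$ is prime to $6$, it is the root system of
a semisimple Lie algebra. No assumption is made on the coradical or on the
group $G$, and no braiding is required.

\smallbreak
The earlier characterizations of quantum groups that we know assume a part of
this structure. Andruskiewitsch and Schneider characterize quantized
enveloping algebras among \emph{pointed} Hopf domains \cite{AS}. Kazhdan and
Wenzl start from the fusion rules of $SL_n$ \cite{KW}. Creutzig, Lentner and
Rupert reconstruct a braided Hopf algebra from a braided category in which a
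commutative algebra and a splitting functor are given \cite{CLR}. The highest
weight theory of Bellamy and Thiel starts from a triangular decomposition
\cite{BT}. General extensions \eqref{eq:seq} were studied by Brown and Couto,
who describe the prime ones with $H$ semisimple \cite{BC}. In our situation
the weights, the algebra and the splitting functor must all be constructed.

\smallbreak
A maximal torus of $G$ acts on the category of $H$-comodules. The growth of
Frobenius--Perron dimensions along this torus gives each equivariant object a
highest weight. Discarding lower terms produces a new monoidal category, and
the main point of the paper is that this category is rigid. The construction
is modelled on Lusztig's truncated convolution \cite{Lu}, and on the
description of parabolic and Levi subgroups by cocharacters \cite{CGP}. The
proof of rigidity relies on the exactness of simple algebras, due to Skryabin
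for Hopf algebras \cite{Sk2} and to Coulembier, Stroi\'nski and Zorman in
general \cite{CSZ}.

\subsection{Statement of the main results}
Fix a finitely generated subgroup $M$ of $\RR$. Every lattice can be realized
in this way, and the choice of an embedding plays the role of a Weyl chamber.
We give $\Vect_M$ the trivial associator and braiding.

\begin{definition}
A \emph{graded category} is a tensor category $\cC$ together with a braided
tensor functor $\Vect_M\to\cZ(\cC)$, $m\mapsto\delta_m$, such that
\begin{itemize}
\item $\delta_m\not\simeq\one$ in $\cC$ for $m\neq0$;
\item $\cC$ has enough projectives, and finitely many simple objects up to
the shifts $X\mapsto X\langle m\rangle=\delta_m\ot X$.
\end{itemize}
Equivalences of graded categories must commute with the central functors from
$\Vect_M$.
\end{definition}

These are the equivariantizations $\cF^T$ of finite tensor categories $\cF$
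by algebraic actions of the torus $T$ with character lattice $M$.

We call a tensor category \emph{connected} if
$\Gr_\CC(\cC)=\Gr(\cC)\ot\CC$ has no zero divisors. The category $\Rep G$ is
connected exactly when $G$ is. If a Hopf algebra $A$ is a domain, then the
category $\comod A$ of finite-dimensional comodules is connected, since
characters embed its complexified Grothendieck ring in $A$.

\begin{definition}\label{def:nichols}
A \emph{Nichols datum} $\cD=(\La,\omega,V,C)$ consists of the following.
\begin{itemize}
\item A subgroup $\La\subset\RR$ containing $M$ with finite index. We put
$\Ga=\La/M$ and write $\bar\lambda$ for the class of $\lambda\in\La$.
\item A $3$-cocycle $\omega\in Z^3(\Ga,\CC^\times)$.
\item An object $V=\bigoplus_{\lambda\in\La,\,\lambda<0}V_\lambda$ of
$\cZ(\Vect_\Ga^\omega)$, where each $V_\lambda$ is a subobject of
$\Ga$-degree $\bar\lambda$, whose Nichols algebra $\toba(V)$ is
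finite-dimensional.
\item A quotient $C$ of $\toba(V)$ as a $\La$-graded left module and
coalgebra.
\end{itemize}
\end{definition}

Such a $V$ is of diagonal type, see Theorem \ref{thm:hlyy}. The $\La$-graded
$\toba(V)$-modules in $\Vect_\Ga^\omega$ form a tensor category in which $C$
is a coalgebra. We write $\cC_\cD$ for the category of $C$-bicomodules in it.
Subsection \ref{sec:third} gives the details and defines equivalence of data.

\begin{mtheorem}\label{thm:one}
The assignment $\cD\mapsto\cC_\cD$ sets up a one-to-one correspondence
between the equivalence classes of
\begin{enumerate}
\item[$(a)$] Nichols data, and
\item[$(b)$] connected graded categories.
\end{enumerate}
\end{mtheorem}

Now consider a sequence \eqref{eq:seq} as above. Let $T$ be a maximal torus
of $G$, with Weyl group $W$ and character lattice $M$, which we embed in
$\RR$. Let $A_T=A\ot_{\cO(G)}\cO(T)$ be the quantum subgroup given by the
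pushout construction of \cite{AGa}.

\begin{mtheorem}\label{thm:two}
Assume that $A$ is a domain, or just that $\comod A$ is connected. Then
$\comod A_T\simeq\cC_\cD$ for a Nichols datum $\cD=(\La,\omega,V,C)$, unique
up to equivalence. Moreover:
\begin{enumerate}
\item[$(a)$] $\comod H$ is tensor equivalent to the category of
$C$-bicomodules in the category of $\toba(V)$-modules in $\Vect_\Ga^\omega$,
and is Morita equivalent to this category of modules.
\item[$(b)$] $H$ has $|\Ga|$ simple comodules, and
$\dim H=|\Ga|\dim\toba(V)$.
\item[$(c)$] There is an injective ring homomorphism
$\ch:\Gr(\comod A)\to\ZZ[\La]^W$. The coefficients of $\ch X$ are
nonnegative and add up to $\dim X$. The highest weight of a simple comodule
has multiplicity one and determines the comodule.
\item[$(d)$] If $\dim H$ is prime to $6$, then $V$ is of finite Cartan type.
\end{enumerate}
\end{mtheorem}

These are statements about tensor categories, so the datum determines $H$ up
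to a $2$-cocycle twist. We do not decide which data come from Hopf domains,
and we do not classify the extensions of the action from $T$ to $G$.

In Section \ref{sec:construct} we build graded categories from more general
objects, called Levi data. In Section \ref{sec:determine} we show that every
graded category, connected or not, comes from a unique Levi datum. Theorems
\ref{thm:one} and \ref{thm:two} are proved in Section \ref{sec:kernels}.

\subsection{Conventions}\label{sec:conv}
We work over $\CC$ and use the terminology of \cite{EGNO}. The category
$\cC^\op$ has the arrows of $\cC$ reversed and the same tensor product.
Half-braidings are written $R\ot X\to X\ot R$. The center
$\cZ(\Vect_\Ga^\omega)$ is the category of Yetter--Drinfeld modules over
$\Ga$ twisted by $\omega^{\pm1}$, the sign depending on conventions. We write
${}_B\cC$, $\cC_B$ and ${}_B\cC_B$ for the categories of modules and
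bimodules over an algebra $B$. For a coalgebra $C$, we write ${}^C\cC^C$ for
the bicomodules, with the cotensor product $\square_C$.

Let $\cC$ be a graded category. No simple object $S$ is isomorphic to a
proper shift of itself, because $S\ot S^*$ has finite length. Choose a
projective $P$ whose shifts generate $\cC$. Then
$\bigoplus_m\Hom(P,P\langle m\rangle)$ is a finite-dimensional $M$-graded
algebra, and $\cC$ is its category of graded modules. In particular $\cC$ has
enough injectives, and $\cC^\op$ is a graded category. The ungraded modules
form the de-equivariantization $\overline\cC$. It is a finite tensor category
with $\overline\cC^{\,T}\simeq\cC$, and forgetting the grading is a tensor
functor $U:\cC\to\overline\cC$; see \cite{ArG} and \cite[2.2]{DEN}. We have
\begin{equation}\label{eq:hom}
\Hom(UX,UY)=\bigoplus_{m\in M}\Hom(X,Y\langle m\rangle).
\end{equation}
The functor $U$ commutes with socles, and identifies the simple objects of
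$\cC$, up to shift, with those of $\overline\cC$ \cite{GG}.

For an algebra $B$ in $\cC$, the functors $\cC_B\to\overline\cC_{UB}$ and
${}_B\cC_B\to{}_{UB}\overline\cC_{UB}$ also forget a grading in this sense,
since the free modules on projective objects generate both sides. Being
exact, faithful and monoidal, $U$ commutes with relative tensor products and
internal Homs, and it detects exactness and isomorphisms.

The adjoint functors and internal Homs used below exist by the following
remark or its dual. In a locally finite abelian category with enough
injectives, consider a left exact contravariant functor to $\Vect$ that
vanishes on all but finitely many simple objects. It is represented by an
ind-object with socle of finite length, hence by an object.

\subsection{Known results}
An algebra $B$ in a finite tensor category $\cF$ is \emph{exact} if the
module category $\cF_B$ is exact in the sense of \cite{EO}.

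\begin{theorem}\label{thm:csz}
For an algebra $B$ in a finite tensor category $\cF$, the following are
equivalent:
\begin{enumerate}
\item[$(a)$] $B$ is exact;
\item[$(b)$] $B$ has no nonzero nilpotent ideal;
\item[$(c)$] $B$ is a finite product of simple algebras;
\item[$(d)$] the tensor product of ${}_B\cF_B$ is exact in each variable;
\item[$(e)$] ${}_B\cF_B$ is rigid. \qed
\end{enumerate}
\end{theorem}

The equivalence of $(a)$, $(b)$ and $(c)$ is the main theorem of \cite{CSZ}.
For $(d)$ and $(e)$ see \cite{EO} and \cite[Thm.~5.1]{SY}.

The next result is a categorical form of Radford's projection theorem. By
Beck's theorem the functor $F$ below is monadic. Its monad is a Hopf monad,
augmented by $i$, and augmented Hopf monads are Hopf algebras in the center
\cite[Sec.~5]{BLV}.

\begin{theorem}\label{thm:blv}
Let $F:\cP\to\cA$ be a tensor functor with a left adjoint, and let
$i:\cA\to\cP$ be a tensor functor with $Fi=\id$. Then there is a canonical
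Hopf algebra $R$ in $\cZ(\cA)$ with a tensor equivalence
$\cP\simeq{}_R\cA$. Under it, $F$ forgets the action and $i$ imposes the
trivial action. \qed
\end{theorem}

The last result is due to Huang, Liu, Yang and Ye, and builds on
\cite{An,H2}. It is not used before Section \ref{sec:kernels}.

\begin{theorem}\label{thm:hlyy}
\cite[Thms.~0.2 and 3.1, Prop.~2.11]{HLYY}
Let $\Ga$ be a finite abelian group.
\begin{enumerate}
\item[$(a)$] The graded object associated with the coradical filtration of a
finite-dimensional pointed coquasi-Hopf algebra over $\Ga$ is the
bosonization of a Nichols algebra.
\item[$(b)$] A finite-dimensional Nichols algebra in $\cZ(\Vect_\Ga^\omega)$
has a diagonal braiding. It is twist equivalent to an ordinary Nichols
algebra of diagonal type with the same generalized Dynkin diagram. \qed
\end{enumerate}
\end{theorem}

\subsection{A descent lemma for bimodules}
We need the two-sided form of faithfully flat descent. If $E$ is an algebra,
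then $E\ot E$ is a coalgebra in the category of $E$-bimodules. Its counit is
the multiplication, and its comultiplication inserts the unit in the middle.

\begin{lema}\label{lema:descent}
Let $\cA$ be an abelian monoidal category with biexact tensor product, in
which tensor products of nonzero objects are nonzero. Let $E\neq0$ be an
algebra such that $\cH={}_E\cA_E$ has biexact tensor product, and put
$D=E\ot E$. Then $Y\mapsto E\ot Y\ot E$ is a monoidal equivalence
$\cA\to{}^D\cH^D$.
\end{lema}

\begin{proof}
The free bimodule functor is exact and faithful and has a right adjoint, so
it is comonadic. Its comonad is $X\mapsto E\ot X\ot E=D\ot_EX\ot_ED$, whose
coalgebras are the $D$-bicomodules.

The diagram $\one\to E\rightrightarrows E\ot E$ is an equalizer, because it
becomes a split equalizer under the exact faithful functor $E\ot-$. Tensor it
on the left with $E\ot Y$ and on the right with $Y'\ot E$. This identifies
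$E\ot Y\ot Y'\ot E$ with $(E\ot Y\ot E)\,\square_D\,(E\ot Y'\ot E)$. These
identifications only insert units, so they respect associativity.
\end{proof}

\section{Constructing graded categories}\label{sec:construct}

The construction has three steps. The first two apply to an arbitrary graded
category $\cC$ and are used again in Section \ref{sec:determine}.

\subsection{First step}
We define highest weights. Put $\mathfrak a=\Hom(M,\RR)$. Let $\Sigma$ be the
direct sum of a set of representatives of the simple objects modulo shift,
chosen to contain $\one$.

\begin{lema}\label{lema:fp}
For each $x\in\mathfrak a$ there is a unique ring homomorphism
$d_x:\Gr(\cC)\to\RR$ that is positive on nonzero objects and satisfies
$d_x(\delta_m)=e^{x(m)}$. For each object $X$, the function
$x\mapsto d_x(X)$ is real analytic.
\end{lema}

\begin{proof}
The additive maps $\phi:\Gr(\cC)\to\RR$ with
$\phi(X\langle m\rangle)=e^{x(m)}\phi(X)$ form a finite-dimensional space.
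Take as coordinates the values on the summands of $\Sigma$. If $S$ and $S'$
are simple, then $S'$ is a quotient of $S'\ot S^*\ot S$, so a shift of $S'$
is a composition factor of $\Sigma\ot S$. Hence the operator
$\phi\mapsto\phi(\Sigma\ot-)$ has a strictly positive matrix. Each entry is a
nonempty finite sum of exponentials $e^{x(m)}$.

Let $d_x$ be its Perron eigenvector, normalized by $d_x(\one)=1$. It is
analytic in $x$ because the Perron eigenvalue is simple. For $Y\neq0$ the map
$d_x(-\ot Y)$ is also a positive eigenvector, so it equals $d_x(Y)d_x$. Thus
$d_x$ is multiplicative. Any homomorphism as in the statement is a positive
eigenvector, which gives uniqueness.
\end{proof}

\begin{lema}\label{lema:tau}
There is a unique real function $\tau$ on nonzero objects such that, with the
convention $\tau(0)=-\infty$,
\begin{enumerate}
\item[$(a)$] $\tau(X)$ is the maximum of $\tau$ on the composition factors of
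$X$;
\item[$(b)$] $\tau(X\ot Y)=\tau(X)+\tau(Y)$;
\item[$(c)$] $\tau(\delta_m)=m$.
\end{enumerate}
Its values form a subgroup $\La\subset\RR$ containing $M$ with finite index.
\end{lema}

\begin{proof}
Let $\iota\in\mathfrak a$ be the inclusion of $M$. There is a constant $c$
such that for $x=r\iota$, $r\geq1$, all entries of the matrix above lie in
$[e^{-cr},e^{cr}]$. The ratios of the coordinates of its Perron vector then
lie in $[e^{-2cr},e^{2cr}]$. So there is a sequence $r\to\infty$ along which
$r^{-1}\log d_{r\iota}(S)$ converges for each summand $S$ of $\Sigma$. It
then converges for every nonzero object, and the limit satisfies
$(a)$--$(c)$.

The difference of two such functions is bounded, by $(a)$ and $(c)$. It is
additive on tensor powers, so it vanishes. Finally, the values form a monoid
containing $M$ whose image in $\RR/M$ is finite. Hence they form a group.
\end{proof}

We call $\tau(X)$ the \emph{degree} of $X$. It is the same in $\cC$ and in
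$\cC^\op$.

\subsection{Second step}
We pass from one graded category to another by taking bimodules.

\begin{definition}
A nonzero algebra $B$ in $\cC$ is \emph{admissible} if all its nonzero
subobjects have degree $0$, and the product of any two of them is nonzero.
\end{definition}

\begin{prop}\label{prop:adm}
Let $B$ be admissible.
\begin{enumerate}
\item[$(a)$] $UB$ is a simple exact algebra, and $\ot_B$ is biexact.
\item[$(b)$] $\tau(N\ot_BN')=\tau(N)+\tau(N')$ for $N\in\cC_B$ and
$N'\in{}_B\cC$.
\item[$(c)$] ${}_B\cC_B$ is a graded category with de-equivariantization
${}_{UB}\overline\cC_{UB}$. The degree of a bimodule is the degree of its
underlying object.
\end{enumerate}
\end{prop}

\begin{proof}
$(a)$ All simple summands of the socle of $B$ have degree $0$. By
\eqref{eq:hom}, every simple subobject of $UB$ is therefore of the form $US$
with $S\subset B$. So the product of two nonzero subobjects of $UB$ is
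nonzero. By Theorem \ref{thm:csz}, $UB$ is exact and is a product of simple
algebras, necessarily with one factor. Module functors out of an exact module
category are exact \cite{EO}, so $-\ot_BN'$ is exact. The other variable is
symmetric.

$(b)$ We may assume $N'\neq0$. The module category $\overline\cC_{UB}$ is
exact and indecomposable. Hence, for simple right modules $N_1$ and $N_2$, a
shift of $N_2$ is a composition factor of $\Sigma\ot N_1$
\cite[Sec.~7.6]{EGNO}. So the operator in the proof of Lemma \ref{lema:fp},
now acting on additive maps on $\Gr(\cC_B)$, is strictly positive. Both $d_x$
and $d_x(-\ot_BN')$ are nonzero nonnegative eigenvectors, so they are
proportional. Evaluation at $B$ gives
\[
d_x(N\ot_BN')\,d_x(B)=d_x(N)\,d_x(N').
\]
Pass to the limit that defines $\tau$, and use $\tau(B)=0$.

$(c)$ A bimodule $X$ has a left dual exactly when the canonical map
$X\ot_B\underline{\Hom}(X,B)\to\underline{\Hom}(X,X)$ is invertible, and
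similarly on the right. This can be checked after applying $U$, so
${}_B\cC_B$ is rigid by $(a)$ and Theorem \ref{thm:csz}. Its unit is simple.
The objects $B\langle m\rangle$ are central, and they have distinct degrees.
The finiteness conditions and the de-equivariantization were noted in
\ref{sec:conv}. The last assertion follows from $(b)$ and the uniqueness in
Lemma \ref{lema:tau}.
\end{proof}

We denote the left dual of a bimodule $X$ by $X^\vee$. Applying the duality
adjunction to the free bimodule $B\ot Y\ot B$ gives
\begin{equation}\label{eq:dual}
\Hom_\cC(Y,X^\vee)=\Hom_{\cC_B}(Y\ot X,B),\qquad Y\in\cC.
\end{equation}

\subsection{Third step}\label{sec:third}
Let $\La\supset M$ and $\Ga$ be as in Definition \ref{def:nichols}. Let
$\cL=\bigoplus_{\gamma\in\Ga}\cL_\gamma$ be a faithfully $\Ga$-graded finite
tensor category. Then
\[
\cL[\La]=\bigoplus_{\lambda\in\La}\cL_{\bar\lambda}
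\]
is a graded category with de-equivariantization $\cL$. Here $\delta_m$ is the
unit object placed in degree $m$.

\begin{definition}
A \emph{Levi datum} $\cD=(\La,\cL,R,C)$ consists of $\La$ and $\cL$ as above,
together with
\begin{itemize}
\item a $\La$-graded Hopf algebra $R=\bigoplus_{\lambda\leq0}R_\lambda$ in
$\cZ(\cL)$, with $R_\lambda\in\cL_{\bar\lambda}$ and $R_0=\one$;
\item a quotient coalgebra $C$ of $R$ in the tensor category
$\cP_\cD={}_R\cL[\La]$ of graded left $R$-modules.
\end{itemize}
Two data are \emph{equivalent} if they have the same $\La$, and some
$\Ga$-graded tensor equivalence $\cL\to\cL'$ carries $R\to C$ to $R'\to C'$,
up to a graded Hopf algebra isomorphism.
\end{definition}

We regard a Nichols datum as the Levi datum
$(\La,\Vect_\Ga^\omega,\toba(V),C)$. This defines equivalence of Nichols
data.

For $X\in\cP_\cD$ and $a\in\La$, the sum of the components of degree at most
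$a$ is a submodule. So the simple objects of $\cP_\cD$ are those of
$\cL[\La]$, with the trivial action. The category $\cP_\cD$ is graded, its
de-equivariantization is ${}_R\cL$, and $\tau(X)$ is the top degree of $X$.

\begin{prop}\label{prop:constr}
The category $\cC_\cD={}^C(\cP_\cD)^C$ is a graded category, and the degree
of an object is its top degree.
\end{prop}

\begin{proof}
Every proper graded submodule of $R$ lies in
$\bigoplus_{\lambda<0}R_\lambda$. So the counit of $C$ factors through each
nonzero quotient module of $C$. In $\cP_\cD^\op$, this says that every
nonzero subobject of the algebra $C$ contains the unit. As $\tau(C)=0$, this
algebra is admissible. Apply Proposition \ref{prop:adm} and reverse the
arrows.
\end{proof}

\section{Determining graded categories}\label{sec:determine}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:levi}
Every graded category is equivalent to $\cC_\cD$ for a Levi datum $\cD$,
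which is unique up to equivalence.
\end{theorem}

Fix a graded category $\cC$, with $\tau$ and $\La$ as in Lemma
\ref{lema:tau}.

\subsection{The category of leading terms}
For $a\in\La$, let $\cC_{\leq a}$ and $\cC_{<a}$ be the Serre subcategories
defined by $\tau\leq a$ and by $\tau<a$. Put
\[
\cG_a=\cC_{\leq a}/\cC_{<a},\qquad \cG=\bigoplus_{a\in\La}\cG_a .
\]
Each $\cC_{\leq a}$ has enough injectives, and each $\cG_a$ is a finite
abelian category. The simple objects of $\cG_a$ are the images of the simple
objects of $\cC$ of degree $a$.

By Lemma \ref{lema:tau}, the tensor product induces biexact functors
$\cG_a\times\cG_b\to\cG_{a+b}$, and tensor products of nonzero objects are
nonzero. Thus $\cG$ is monoidal, and the quotient functor
\[
j^*:\bigoplus_{a\in\La}\cC_{\leq a}\to\cG
\]
is exact and monoidal. When we apply $j^*$ to an object of degree $a$, we
regard the object as lying in $\cC_{\leq a}$.

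Let $j_*$ be the right adjoint of $j^*$. It is lax monoidal, and
$j^*j_*\simeq\id$. For $Y\in\cG_a$, adjunction shows that every nonzero
subobject of $j_*Y$ has degree $a$. If $E$ is an algebra in $\cG_0$, the
adjunction lifts to one between $j_*E$-modules and $E$-modules, and likewise
for bimodules.

The duality of $\cC$ does not descend to $\cG$, since $\tau(X^*)$ can be
larger than $-\tau(X)$. We shall prove nevertheless that $\cG$ is rigid. The
argument is first carried out for bimodules over a well chosen algebra.

Let $S$ be a simple object of $\cG_0$. Its internal endomorphism algebra
$E_S\in\cG_0$ is defined by $\Hom(Y,E_S)=\Hom(Y\ot S,S)$.

\begin{lema}\label{lema:BS}
The algebra $B_S=j_*E_S$ is admissible.
\end{lema}

\begin{proof}
A nonzero subobject $Y\subset E_S$ acts nontrivially on $S$, so $Y\cdot S=S$.
Hence products of nonzero subobjects of $E_S$ are nonzero. A nonzero
subobject of $B_S$ has degree $0$, so $j^*$ takes it to a nonzero subobject
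of $E_S$. Since $j^*$ preserves products of subobjects, the lemma follows.
\end{proof}

For simple objects of $\cG_0$, write $S\rightsquigarrow S'$ if $S'$ is a
quotient of $Y\ot S$ for some $Y\in\cG_0$. This is a preorder on a finite
set. Call $S$ \emph{recurrent} if $S\rightsquigarrow S'$ implies
$S'\rightsquigarrow S$. Recurrent objects exist by finiteness.

\subsection{Bimodules attached to a recurrent object}
We say that a bimodule is \emph{pure of degree $a$} if all its composition
factors, as a bimodule, have degree $a$.

\begin{prop}\label{prop:key}
Let $S$ be recurrent. Put $E=E_S$, $B=B_S$ and $\cP={}_B\cC_B$.
\begin{enumerate}
\item[$(a)$] $\tau(X^\vee)=-\tau(X)$ for every simple $X\in\cP$.
\item[$(b)$] The direct sums of pure objects form a $\La$-graded tensor
subcategory $\cP^\pure$ of $\cP$.
\item[$(c)$] Each $X\in\cP$ has a unique finite increasing filtration
$(F_aX)_{a\in\La}$ such that $\gr_aX$ is pure of degree $a$. The functor
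$\gr:\cP\to\cP^\pure$ is a tensor functor, and it is the identity on
$\cP^\pure$.
\item[$(d)$] $j^*$ and $j_*$ are inverse monoidal equivalences between
$\cP^\pure$ and ${}_E\cG_E$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lema:BS}, Proposition \ref{prop:adm} applies to $B$.

$(a)$ Let $a=\tau(X)$. The evaluation $X^\vee\ot_BX\to B$ is surjective, so
$\tau(X^\vee)\geq-a$.

For the other inequality, choose $Y_0\in\cC$ of degree $-a$. Then
$N=Y_0\ot X$ is a right $B$-module of degree $0$, while $j_*S$ is a left
$B$-module of degree $0$. By Proposition \ref{prop:adm} $(b)$,
\[
j^*N\ot_ES=j^*(N\ot_Bj_*S)\neq0 .
\]
Let $S'$ be a simple quotient of this object. It is a quotient of
$j^*N\ot S$, so $S\rightsquigarrow S'$. Since $S$ is recurrent, there is an
epimorphism $Y_1\ot S'\to S$ with $Y_1\in\cG_0$. We obtain an epimorphism
\[
(Y_1\ot j^*N)\ot_ES\to S .
\]
By the definition of $E$, it corresponds to a nonzero right $E$-linear map
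$Y_1\ot j^*N\to E$. By adjunction, this gives a nonzero right $B$-linear map
$j_*Y_1\ot Y_0\ot X\to B$. Now \eqref{eq:dual} shows that $X^\vee$ has a
nonzero subobject $Y$ in $\cC$ with $\tau(Y)\leq-a$. The simple bimodule
$X^\vee$ is a quotient of $B\ot Y\ot B$. Hence $\tau(X^\vee)\leq-a$.

$(b)$ By $(a)$, left and right duality change the sign of the degree of a
pure object. Let $X$ and $X'$ be simple of degrees $a$ and $a'$, and let $Z$
be a composition factor of $X\ot_BX'$. Then $\tau(Z)\leq a+a'$. Since
$Z^\vee$ is a composition factor of $X'^\vee\ot_BX^\vee$, part $(a)$ also
gives $-\tau(Z)\leq-a-a'$. So $X\ot_BX'$ is pure of degree $a+a'$.

$(c)$ Consider an extension $0\to B\to Z'\to Z\to0$ in $\cP$ with
$\tau(Z)<0$. Then $j^*B\to j^*Z'$ is invertible, and the bimodule map
$Z'\to j_*j^*Z'\simeq B$ is a retraction. Thus $\Ext^1_\cP(Z,B)=0$. For
simple $X$ and $X'$ with $\tau(X)<\tau(X')$, it follows by $(a)$ that
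\[
\Ext^1_\cP(X,X')=\Ext^1_\cP(X'^\vee\ot_BX,B)=0 .
\]
So any composition series can be rearranged to make the degrees increase.
This gives the filtration. Necessarily $F_aX$ is the largest subbimodule of
degree at most $a$, so the filtration is unique and functorial. The functor
$F_a$ is left exact and the length of $F_aX$ is additive in $X$. Hence $F_a$
and $\gr$ are exact.

The tensor product of the filtrations of $X$ and $X'$ has graded pieces
$\bigoplus_{a+b=c}\gr_aX\ot_B\gr_bX'$. These are pure of degree $c$ by $(b)$.
By uniqueness this is the filtration of $X\ot_BX'$, so $\gr$ is monoidal.

$(d)$ If $Y$ is an $E$-bimodule in $\cG_a$, then $j_*Y$ has no nonzero
subobject of degree less than $a$. So it is pure of degree $a$, by $(c)$. Now
let $X$ be pure of degree $a$. The kernel and cokernel of $X\to j_*j^*X$ are
pure of degree $a$ and lie in $\cC_{<a}$, so they vanish. Thus $j^*$ and
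$j_*$ are inverse equivalences, and $j^*$ is monoidal.
\end{proof}

\begin{prop}\label{prop:rigid}
The category $\cG_0$ is rigid, and $\one$ is recurrent.
\end{prop}

\begin{proof}
Choose a recurrent $S$ and put $E=E_S$. By Proposition \ref{prop:key} $(b)$
and $(d)$, the category $\cH={}_E(\cG_0)_E$ is a finite tensor category. By
Lemma \ref{lema:descent}, $\cG_0^\op$ is monoidally equivalent to the
category of bimodules over the algebra $E\ot E$ in $\cH^\op$. Its tensor
product is biexact, so it is rigid by Theorem \ref{thm:csz}. For any simple
$S'\in\cG_0$, the evaluation of $S'$ now shows that
$S'\rightsquigarrow\one$.
\end{proof}

We may therefore take $S=\one$ in Proposition \ref{prop:key}. Then $E=\one$.
From now on we put
\[
\nabla=j_*\one,\qquad \cP={}_\nabla\cC_\nabla .
\]
Thus $\cG\simeq\cP^\pure$ is a tensor category.

\begin{obs}
Let $\cC$ be the category of graded modules over a finite-dimensional
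$\ZZ$-graded Hopf algebra $H=\bigoplus H_m$. Then $\tau$ is the top degree,
and $\cG_0$ is the category of modules over the bialgebra
$H_0/\sum_{m>0}H_{-m}H_m$. Proposition \ref{prop:rigid} says that this
bialgebra is a Hopf algebra, although the antipode of $H$ need not preserve
the ideal that defines it.
\end{obs}

\subsection{The datum of a graded category}
The graded category $\cG$ has a faithful $\La$-grading in which $\delta_m$
has degree $m$. Its de-equivariantization $\cL=\overline\cG$ is therefore
faithfully $\Ga$-graded. By \eqref{eq:hom}, $U$ restricts to equivalences
$\cG_\lambda\to\cL_{\bar\lambda}$. We use them to identify
$\cP^\pure=\cG=\cL[\La]$.

\begin{lema}\label{lema:R}
There is a canonical Hopf algebra $R$, as in a Levi datum, and an equivalence
of graded categories $\cP\simeq{}_R\cL[\La]$ under which $\gr$ forgets the
action.
\end{lema}

\begin{proof}
Apply Theorem \ref{thm:blv} to $\gr$ and the inclusion of $\cP^\pure$. We get
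a Hopf algebra $R$ in $\cZ(\cG)$ with $\cP\simeq{}_R\cG$, such that pure
objects have the trivial action. As $\La$ is abelian, the homogeneous
components of $R$ are subobjects in $\cZ(\cG)$.

The central structure of $\delta_m$ is defined on all of $\cP$ and is
preserved by $\gr$. So the isomorphism $\delta_m\ot X\to X\ot\delta_m$ is
$R$-linear for each module $X$. Take $X=R$ and restrict to the unit of $R$.
This shows that the half-braiding of $R$ at $\delta_m$ is inverse to the
half-braiding of $\delta_m$ at $R$. Hence the half-braiding of $R$ commutes
with shifts and descends to $\cL$. Thus $R$ is a $\La$-graded Hopf algebra in
$\cZ(\cL)$.

The submodule $F_0R$ of the regular module contains the unit, so it is all of
$R$. The quotient module $\gr_0R$ is pure, so it has the trivial action. It
is generated by the unit, and therefore $R_0=\one$.
\end{proof}

\begin{lema}\label{lema:C}
The coalgebra $C=\nabla\ot\nabla$ in $\cP$ is canonically a quotient
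coalgebra of $R$.
\end{lema}

\begin{proof}
We have $\tau(C)=0$, and $j^*$ takes the counit $C\to\nabla$ to an
isomorphism. So $\gr C$ is a coalgebra in nonpositive degrees with
$\gr_0C=\one$. The inclusion $\one\to\gr C$ is then a coalgebra map. It
extends to a module map $R\to C$, which is a coalgebra map because the
comultiplication and counit of $C$ are $R$-linear. Its cokernel $Z$ has
negative degree. Hence
$\Hom_\cP(\nabla\ot\nabla,Z)=\Hom_\cC(\one,Z)=0$, and $Z=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:levi}]
We have attached to $\cC$ a Levi datum $\cD(\cC)=(\La,\cL,R,C)$. Lemma
\ref{lema:descent}, applied to $\nabla$, gives an equivalence
$\cC\simeq{}^C\cP^C=\cC_{\cD(\cC)}$ of graded categories. The definition of
$\cD(\cC)$ involves no choices, so equivalent categories have equivalent
data. Clearly, equivalent data give equivalent categories. It remains to show
that $\cD(\cC_\cD)$ is equivalent to $\cD$ for each Levi datum
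$\cD=(\La,\cL,R,C)$.

Put $\cC=\cC_\cD$. The object $B=C\ot C$ is an algebra in $\cC$. Its unit is
$\Delta:C\to C\ot C$, and its multiplication is
$\id\ot\varepsilon\ot\id$ on $B\,\square_C\,B=C\ot C\ot C$. Lemma
\ref{lema:descent}, applied in $\cP_\cD^\op$, gives an equivalence
\[
\Psi:\cP_\cD\to{}_B\cC_B,\qquad X\mapsto C\ot X\ot C .
\]
By Proposition \ref{prop:constr}, the underlying object of $\Psi(X)$ has
degree $\tau(X)$.

The unit of $B$ is an isomorphism in degree $0$, so $j^*B=\one$. Adjunction
gives an algebra map $B\to j_*j^*B=\nabla$ whose kernel and cokernel have
negative degree. Regard it as a map of $B$-bimodules, that is, as a map
$\one\to X$ in $\cP_\cD$ which is bijective in all nonnegative degrees. Then
$X=\one\oplus X'$, where $X'$ is the submodule formed by the components of
negative degree. Since $\nabla$ has no nonzero subobject of negative degree,
$X'=0$. Thus $B=\nabla$.

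So $\Psi$ identifies $\cP_\cD$ with $\cP$. It identifies the trivial modules
with $\cP^\pure$ and the forgetful functor with $\gr$. Hence Lemma
\ref{lema:R} recovers $\cL$ and $R$. The coalgebra of Lemma \ref{lema:C} is
$B\,\square_C\,B=\Psi(C)$, with comultiplication $\Psi(\Delta)$ and counit
$\Psi(\varepsilon)$. Finally, the map $R\to C$ is determined by its component
of degree $0$, which is fixed by the counit.
\end{proof}

\subsection{Characters}
The algebra $\nabla$ also yields a restriction map from $\cC$ to $\cL[\La]$
at the level of Grothendieck rings.

\begin{prop}\label{prop:ch}
There is a $\ZZ M$-linear ring homomorphism
$\ch:\Gr(\cC)\to\Gr(\cL[\La])$ such that, for $S$ simple, $\ch S-[j^*S]$ is a
sum of classes of simple objects of degree less than $\tau(S)$. The map $\ch$
is injective. Its complexification becomes bijective after inverting the
nonzero elements of $\CC M$.
\end{prop}

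\begin{proof}
The simple objects of $\cP$ are the $X=j_*Y$, with $Y$ simple in some
$\cG_a$. We claim that $X$ is simple as a right $\nabla$-module. A nonzero
right submodule has image $Y$ under $j^*$, so the corresponding quotient $N$
has degree less than $a$. Then $N\ot_\nabla X^\vee$ has negative degree, and
\[
\Hom_{\cC_\nabla}(X,N)=\Hom_\cC(\one,N\ot_\nabla X^\vee)=0 .
\]
So $N=0$, as claimed.

These right modules are distinguished by $j^*$. Every right module $N$ is a
quotient of the bimodule $\nabla\ot N$, so there are no other simple right
modules. Hence forgetting the left action gives an isomorphism of right
$\Gr(\cP)$-modules $\Gr(\cP)\to\Gr(\cC_\nabla)$.

The left action of $\Gr(\cC)$ on $\Gr(\cC_\nabla)$ commutes with the right
action. It is therefore given by a ring homomorphism
\[
\ch:\Gr(\cC)\to\Gr(\cP)=\Gr(\cL[\La]),\qquad \ch X=[X\ot\nabla].
\]
For $S$ simple we have $j^*(S\ot\nabla)=j^*S$, which gives the leading term
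of $\ch S$. Injectivity follows by looking at leading terms. Both rings are
free $\ZZ M$-modules of the same finite rank, which gives the last assertion.
\end{proof}

\section{Determining Frobenius kernels}\label{sec:kernels}

\subsection{Connected graded categories}
Theorem \ref{thm:one} follows from Theorem \ref{thm:levi} and the next two
lemmas. Let $\cD=(\La,\cL,R,C)$ be a Levi datum.

\begin{lema}\label{lema:pointed}
The category $\cC_\cD$ is connected if and only if
$\cL\simeq\Vect_\Ga^\omega$, with its natural grading, for some $\omega$.
\end{lema}

\begin{proof}
If $\cL=\Vect_\Ga^\omega$, then $\ch$ embeds $\Gr_\CC(\cC_\cD)$ in the domain
$\CC[\La]$.

Conversely, let $\cC_\cD$ be connected. By Proposition \ref{prop:ch},
$\Gr_\CC(\cL[\La])$ embeds in a central localization of $\Gr_\CC(\cC_\cD)$,
so it is a domain. Its finite-dimensional subalgebra $\Gr_\CC(\cL_{\bar0})$
must be $\CC$. So $\one$ is the only simple object of $\cL_{\bar0}$. In a
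finite tensor category in characteristic zero, $\Ext^1(\one,\one)=0$
\cite[Thm.~4.4.1]{EGNO}. Hence $\cL_{\bar0}=\Vect$. For a simple $Y\in\cL$,
the object $Y\ot Y^*$ is then a multiple of $\one$, with multiplicity
$\dim\Hom(Y,Y)=1$. So $Y$ is invertible, and each $\cL_\gamma$ is equivalent
to $\Vect$.
\end{proof}

\begin{lema}
If $\cL=\Vect_\Ga^\omega$, then $R=\toba(V)$, where $V$ is the object of
primitive elements of $R$.
\end{lema}

\begin{proof}
The grading shows that the coradical of $R$ is $R_0=\one$, and the same holds
for the dual $R^*$. So the bosonizations of $R$ and $R^*$ are
finite-dimensional pointed coquasi-Hopf algebras over $\Ga$. By Theorem
\ref{thm:hlyy} $(a)$, both $R$ and $R^*$ are generated by their primitive
elements.

For $R$, this means that $T(V)\to R$ is surjective. For $R^*$, it means that
$V\to R^+/(R^+)^2$ is injective. So the kernel of $T(V)\to R$ is a Hopf ideal
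contained in $\bigoplus_{n\geq2}V^{\ot n}$, and there is a surjection
$R\to\toba(V)$. It is injective on primitive elements, hence injective.
\end{proof}

\subsection{From $G$ to its maximal torus}
Let a connected affine algebraic group $G$ act algebraically on a finite
tensor category $\cF$. Let $T$, $W$ and $M$ be as in Theorem \ref{thm:two}.
We must show that connectedness passes from $\cF^G$ to $\cF^T$. This needs an
argument, since $A_T$ can have nilpotent elements when $A$ is a domain.

\begin{lema}\label{lema:clifford}
The group $W$ acts on $\Gr(\cF^T)$ by ring automorphisms that permute the
simple objects and extend its action on $M$. Restriction identifies
$\Gr(\cF^G)$ with $\Gr(\cF^T)^W$.
\end{lema}

\begin{proof}
The normalizer of $T$ acts on $\cF^T$ by tensor autoequivalences. The rest is
Clifford theory. Being connected, $G$ fixes the isomorphism class of each
simple object $S$ of $\cF$. The pairs formed by $g\in G$ and an isomorphism
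$g(S)\to S$ make up a central extension $G_S$ of $G$ by $\CC^\times$. This is
a connected affine algebraic group. The preimage $T_S$ of $T$ is a maximal
torus of $G_S$, with Weyl group $W$.

The isotypic components of the socle of an equivariant object are equivariant
subobjects. So the simple objects of $\cF^G$ are the $S\ot N$, where $S$ is
simple and $N$ is an irreducible $G_S$-module on which $z\in\CC^\times$ acts
by $z^{-1}$. The same description holds for $T$ and $T_S$, compatibly with
restriction and with the action of the normalizer. The lemma thus follows
from the classical isomorphism $\Gr(\Rep G_S)\simeq\Gr(\Rep T_S)^W$. The
latter holds for any connected affine group, as the unipotent radical acts
trivially on irreducible modules.
\end{proof}

\begin{prop}\label{prop:GtoT}
If $\cF^G$ is connected, then so is $\cF^T$.
\end{prop}

\begin{proof}
Put $K=\Gr_\CC(\cF^T)$. By Lemma \ref{lema:fp}, the maps $d_x$ define a ring
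homomorphism $d$ from $K$ to the ring of complex-valued real analytic
functions on $\mathfrak a$. This ring is a domain, so it suffices to prove
that $J=\ker d$ is zero. Distinct exponentials are linearly independent, so
$J\cap\CC M=0$. The uniqueness in Lemma \ref{lema:fp} gives
\begin{equation}\label{eq:W}
d_{wx}(wy)=d_x(y),\qquad w\in W,\ x\in\mathfrak a,\ y\in K .
\end{equation}
Hence $J$ is stable under $W$.

Suppose that $0\neq y\in J$. As $W$ acts faithfully on $M$, the homomorphisms
$m\mapsto\delta_{wm}$ are linearly independent over the fraction field of
$\CC M$, by Dedekind's lemma. Since $K$ is free over $\CC M$, there is
$m\in M$ such that
\[
z=\sum_{w\in W}\delta_{wm}\,w(y)\neq0 .
\]
Then $z\in J\cap K^W$. By Lemma \ref{lema:clifford}, $K^W$ is a domain. It is
a finite module over its central subring $(\CC M)^W$, so $z$ satisfies a
nonzero polynomial equation over this subring. After cancelling powers of
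$z$, the constant term is nonzero. But it lies in $J\cap\CC M$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
The algebra $A$ is affine, noetherian and PI. It is faithfully flat over
$\cO(G)$ \cite{Sch}, and its antipode is bijective \cite{Sk1}. Put
$\cF=\comod H$. The central sequence \eqref{eq:seq} gives an algebraic action
of $G$ on $\cF$ with $\comod A\simeq\cF^G$ and $\comod A_T\simeq\cF^T$; see
\cite{ArG,AGP} and \cite[2.2, 2.3]{DEN}. The category $\cF^T$ is graded. (In
Hopf-theoretic terms, it has enough projectives because $A_T$ is an extension
of co-Frobenius Hopf algebras \cite{AC}.)

The finite-dimensional algebra $\Gr_\CC(\Rep\pi_0(G))$ embeds in the domain
$\Gr_\CC(\cF^G)$, so $G$ is connected. By Proposition \ref{prop:GtoT} and
Theorem \ref{thm:one}, $\cF^T\simeq\cC_\cD$ for a Nichols datum $\cD$, unique
up to equivalence.

$(a)$ De-equivariantize, using Propositions \ref{prop:adm} $(c)$ and
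\ref{prop:constr}. The category of ungraded $\toba(V)$-modules is
$\overline\cP={}_{U\nabla}\cF_{U\nabla}$. It is Morita equivalent to $\cF$
because $U\nabla$ is simple and exact.

$(b)$ Each $\cG_\lambda$ has one simple object, so $\tau$ is a bijection from
the simple objects of $\cF^T$ to $\La$. Hence $\cF$ has $|\Ga|$ simple
objects. The category $\overline\cP$ has $|\Ga|$ simple objects, all
invertible, and their projective covers are free modules of rank one. Its
Frobenius--Perron dimension is therefore $|\Ga|\dim\toba(V)$. This dimension
is a Morita invariant \cite{EO}, so it equals $\dim H$.

$(c)$ Compose restriction to $T$ with the map of Proposition \ref{prop:ch}.
The result is injective and has nonnegative coefficients. Extend
$x\in\mathfrak a$ linearly to $M\ot\mathbb Q$. By the uniqueness in Lemma
\ref{lema:fp}, $d_x(X)$ is obtained from $\ch X$ by substituting
$e^{x(\lambda)}$ for $\lambda$. Then \eqref{eq:W} shows that $\ch$ is
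$W$-equivariant on $\Gr(\cF^T)$. So $\La$ is $W$-stable, and characters of
$A$-comodules are $W$-invariant. Taking $x=0$ gives the formula for $\dim X$.

Let $S\ot N$ be a simple object of $\cF^G$, as in Lemma \ref{lema:clifford}.
Its restriction to $T$ is a sum of shifts of one simple object, whose
multiplicities are the weight multiplicities of $N$. The largest degree is
attained exactly once, at the highest weight of $N$ for the positive system
given by $M\subset\RR$. This degree determines the corresponding simple
object of $\cF^T$, hence both $S$ and the highest weight of $N$.

$(d)$ We use Theorem \ref{thm:hlyy} $(b)$. The dimension of a
finite-dimensional Nichols algebra of diagonal type is the product, over the
positive roots $\beta$, of the orders of the labels $q_{\beta\beta}$. By
$(b)$, these orders are prime to $6$. In the rank two table of \cite{H2},
every diagram that is not of Cartan type is Weyl equivalent to one with a
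vertex label of order $2$ or $3$. So all subdiagrams of $V$ of rank two are
of Cartan type, and hence so is $V$. Its Cartan matrix is of finite type by
\cite{H1}.
\end{proof}

\subsection{Consequences and examples}
There can be infinitely many Hopf algebras of a given dimension. For
Frobenius kernels, finiteness holds up to Morita equivalence.

\begin{cor}
In each dimension, the Hopf algebras $H$ of Theorem \ref{thm:two} fall into
finitely many Morita equivalence classes.
\end{cor}

\begin{proof}
By Theorem \ref{thm:two} $(b)$, $|\Ga|$ and $\dim V$ are bounded. The group
$H^3(\Ga,\CC^\times)$ is finite and $\cZ(\Vect_\Ga^\omega)$ is a fusion
category. So there are finitely many triples $(\Ga,\omega,V)$, and they
determine the Morita class by Theorem \ref{thm:two} $(a)$.
\end{proof}

\begin{exa}
$(a)$ Let $A=\cO_\epsilon(G)$, with $\epsilon$ of order $\ell$ as in
\cite{AGa}. Let $P$ be the weight lattice and $\Phi_+$ the set of positive
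roots. Then $M=\ell P$, $\La=P$, and $\tau$ is the largest weight. The
algebra $\nabla$ is the dual baby Verma module of highest weight $0$. Theorem
\ref{thm:two} $(b)$ gives $\dim\toba(V)=\ell^{2|\Phi_+|}$. Since
$[C]=\ch\nabla$, we get $\dim C=\ell^{|\Phi_+|}$. Thus the coalgebra $C$ is
needed already in the basic example.

$(b)$ Let $V$ be any braided vector space of diagonal type and dimension
$\theta$, such that $\toba(V)$ is finite-dimensional and the entries of the
braiding matrix are $n$-th roots of $1$. Then $A=\toba(V)\#\CC[\ZZ^\theta]$
is finite over the central Hopf subalgebra $\CC[n\ZZ^\theta]$, and $\comod A$
is connected. So under the weaker hypothesis of Theorem \ref{thm:two}, the
super and exceptional families of \cite{H2} cannot be omitted.
\end{exa}

We finish by showing that centrality is only a mild restriction. Up to a
finite group, Theorem \ref{thm:two} covers all the Hopf domains that are
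commutative-by-finite in the sense of \cite{BC}.

\begin{prop}
Let $A$ be a Hopf algebra that is a finite module over a normal Hopf
subalgebra $B=\cO(G)$. Then there is a Hopf algebra surjection $A\to\CC F$,
with $F$ a finite group, whose coinvariants form a Hopf subalgebra $A_1$
containing $B$ in its center. If $A$ is a domain, then Theorem \ref{thm:two}
applies to $A_1$.
\end{prop}

\begin{proof}
The adjoint action $a\cdot f$ of $A$ on $B$ factors through $H=A/B^+A$, and
satisfies
\begin{equation}\label{eq:yd}
a_{(1)}f_{(1)}\ot a_{(2)}\cdot f_{(2)}
=(a_{(1)}\cdot f)_{(1)}a_{(2)}\ot(a_{(1)}\cdot f)_{(2)} .
\end{equation}
Projecting the first factor to $H$ gives
$h_{(1)}\ot h_{(2)}\cdot f=h_{(2)}\ot h_{(1)}\cdot f$ for $h\in H$. So the
matrix coefficients of the $H$-module $B$ are central in $H^*$. They generate
a commutative Hopf subalgebra $\CC^F$, which gives the surjection
$A\to\CC F$. Let $A_1$ and $A_1'$ be its left and right coinvariants. Both
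contain $B$.

For $a\in A_1$ we have $a_{(1)}\cdot f\ot a_{(2)}=f\ot a$. Multiplying the
two factors gives $af=fa$. The right side of \eqref{eq:yd} is then
$af_{(1)}\ot f_{(2)}$. The elements $f_{(1)}b\ot f_{(2)}$ with $f,b\in B$
span $B\ot B$, so $a_{(1)}\ot a_{(2)}\cdot f=a\ot f$ for all $f\in B$. This
means that $a\in A_1'$. The antipode interchanges $A_1$ and $A_1'$, so they
coincide, and $A_1$ is a Hopf subalgebra.
\end{proof}

\end{document}
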